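\documentclass[12pt]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CI}{\mathcal{I}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CQ}{\mathcal{Q}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\dee}{\,\mathrm{d}}
\DeclareMathOperator{\den}{den}
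\renewcommand{\phi}{\varphi}
\renewcommand{\mod}[1]{\,({\rm mod}\,#1)}

\begin{document}

\title{Sieve weights in arbitrary intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how far the sum of a smoothed M\"obius divisor sum over an interval can be from its expected value, when the interval is allowed to lie anywhere. For level $R$ and smoothing exponent $A\ge0$, the largest deviation has order $R/(\log R)^{A+1/2}$. Behind this is the estimate
\[
\sup_{x\in\R}\Big|\sum_{d\le R}\mu(d)e(x/d)\Big|\asymp\frac{R}{\sqrt{\log R}} .
\]
Even the bound $o(R)$ appears to be new when the size of $x$ is unrestricted.

The main step is an inverse theorem for the Chinese Remainder Theorem. Given one residue class $a_p$ modulo each prime, the resulting fractions $a_d/d$ are equidistributed, except for those $d$ on which the classes agree with one of boundedly many rational numbers. In particular, Hooley's theorem on roots of polynomial congruences survives if a single root is chosen, arbitrarily, modulo each prime.
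\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A sieve studies the integers without small prime factors through a divisor sum $\sum_{d|n}\lambda_d$, where $\lambda_d=0$ for $d>R$. Such a function is easy to sum over an interval. With $\psi(t)=t-\lfloor t\rfloor-1/2$, we have
\begin{equation}\label{basic}
\sum_{x<n\le x+y}\ \sum_{d|n}\lambda_d
=y\sum_{d\le R}\frac{\lambda_d}{d}+\sum_{d\le R}\lambda_d\,\psi\Big(\frac xd\Big)-\sum_{d\le R}\lambda_d\,\psi\Big(\frac{x+y}d\Big).
\end{equation}
The last two sums are usually bounded by $\sum_d|\lambda_d|$. This ignores all cancellation, but it gives results that hold wherever the interval lies.

The weights that arise in Selberg's sieve are modelled by
\[
M_{f_A}(n;R)=\sum_{d|n}\lambda_d,\qquad \lambda_d=\mu(d)\Big(\frac{\log(R/d)}{\log R}\Big)^A\quad(d\le R).
\]
Granville, Koukoulopoulos and Maynard \cite{GKM} found the even moments of $M_{f_A}(n;R)$ over intervals so long that the remainder terms can be discarded, and showed how these moments depend on the smoothing exponent $A$. Our subject is the remainder in \eqref{basic}. We put
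\[
\Delta_A(R):=\sup_{x,y\ge0}\Big|\sum_{x<n\le x+y}M_{f_A}(n;R)-y\sum_{d\le R}\frac{\lambda_d}{d}\Big| .
\]
Trivially $\Delta_A(R)\ll_A R/(\log R)^A$. Must there be cancellation in \emph{every} interval, and if so, how much?

By Fourier analysis, this is a question about the sums
\begin{equation}\label{recip}
\sum_{d\le R}\mu(d)e(x/d),\qquad e(t):=e^{2\pi it}.
\end{equation}
For the phase $e(xd)$, Davenport \cite{Dav} proved long ago that there is cancellation uniformly in $x$. For the phase $e(x/d)$, the known methods need $x$ to be small. Vinogradov's method, applied to these sums by Walfisz \cite{Wal} (see also Suzuki \cite{Suz}), stops when $\log x$ is about $(\log R)^{3/2}$. There are similar restrictions on the modulus in the work on short Kloosterman sums by Karatsuba \cite{Kar}, Bourgain and Garaev \cite{BG}, Gong and Jia \cite{GJ} and Korolev \cite{Kor}. The same is true of the numerator in the bilinear estimates of Duke, Friedlander and Iwaniec \cite{DFI}.

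When $x$ is unrestricted, we may prescribe its residue class modulo every prime $p\le R$, so there are $e^{(1+o(1))R}$ integers $x$ to consider. The problem then concerns an arbitrary choice of one residue class for each prime. This is also the setting of the Brun--Titchmarsh inequality and of Jacobsthal's problem (see \cite{OAI} for recent progress on the latter).

\subsection{Real characters limit the cancellation}\label{example}

There is no analogue for \eqref{recip} of the arbitrary power of $\log R$ that Davenport saves. Choose an integer $x$ with $3x\equiv1\mod p$ for all primes $p\le R$ with $p\equiv2\mod3$, and choose $x$ at random modulo the other primes. If $d\le R$ is square-free and composed of primes of the first kind, then $d\equiv\mu(d)\mod3$, and so
\begin{equation}\label{third}
\frac xd=\frac{(3x-1)/d}{3}+\frac1{3d}\equiv-\frac{\mu(d)}3+\frac1{3d}\pmod 1 .
\end{equation}
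Thus $e(x/d)$ reads off the sign of $\mu(d)$. There are $\asymp R/\sqrt{\log R}$ such $d$, and the other terms of \eqref{recip} have mean zero. As in \cite[Theorem 1.5]{GKM}, a real character is imitating the M\"obius function; here it does so on half of the primes.

Our first two theorems say that no choice of $x$ does better than this, apart from a constant factor.

\begin{thm}\label{thm-weights}
Fix a real number $A\ge0$. For all sufficiently large $R$ we have
\[
\Delta_A(R)\asymp_A\frac{R}{(\log R)^{A+1/2}} .
\]
\end{thm}

\begin{thm}\label{thm-mobius}
Let $\Psi$ be a function of period $1$ and mean value $0$, with total variation $V(\Psi)<\infty$ over a period. For $R\ge2$ we have
\begin{equation}\label{upper}
\sup_{x\in\R}\Big|\sum_{d\le R}\mu(d)\Psi(x/d)\Big|\ll V(\Psi)\frac{R}{\sqrt{\log R}},
\end{equation}
with an absolute implied constant. If $\Psi(t)=e(t)$ or $\Psi(t)=\psi(t)$, and $R$ is large, then the left side is also $\gg R/\sqrt{\log R}$.
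\end{thm}

We know of no earlier bound $o(R)$ for the left side of \eqref{upper} in either of these two cases.

\subsection{An inverse theorem for the Chinese Remainder Theorem}

The example of Section \ref{example} works because $x$ is congruent to the rational number $1/3$ modulo many primes. We will show that this is essentially the only way for the fractions $x/d$ to be badly distributed.

Write $\CL=\log R$, and let $\den(\rho)$ be the denominator of a rational number $\rho$. If $x\in\Z$ and $\rho=u/v$ in lowest terms, then $x\equiv\rho\mod n$ means that $n\mid vx-u$. We call $\rho$ \emph{small} if
\[
\den(\rho)\le\CL^{50}\quad\text{and}\quad|\rho|\le R\CL^{50},
\]
and we set
\[
\CD(\rho):=\Big\{d\le R:\ \den\Big(\frac{x-\rho}{d}\Big)\le\CL^{50}\Big\}.
\]
If $d\in\CD(\rho)$, then $x\equiv\rho\mod p$ for every prime factor $p>\CL^{50}$ of $d$. The sets $\CD(\rho)$ play the role of major arcs.

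\begin{thm}\label{thm-structure}
Fix $\epsilon\in(0,1/4)$, and let $R$ be large in terms of $\epsilon$. For every integer $x$ there is a set $\CR$ of at most $6/\epsilon$ small rational numbers with the following properties, where $\CD:=\bigcup_{\rho\in\CR}\CD(\rho)$.
\begin{enumerate}
\item[(a)] For every multiplicative function $f$ with $|f|\le1$ and every integer $h\in[1,\CL^2]$,
\[
\sum_{\substack{d\le R\\ d\notin\CD}}f(d)e(hx/d)\ll_\epsilon\frac{R}{(\log R)^{1-\epsilon}} .
\]
\item[(b)] Only $O_\epsilon(R/(\log R)^{1-\epsilon})$ integers lie in $\CD(\rho)$ for two different $\rho\in\CR$.
\end{enumerate}
\end{thm}

\begin{rem}
The exponent $1$ of $\log R$ in part (a) cannot be increased. Take an $x$ for which $\CR$ is empty, let $f(p)=e(-x/p)$ for $R/2<p\le R$, and let $f$ vanish on all other prime powers.
\end{rem}

\subsection{Equidistribution with one class for each prime}

Hooley \cite{Hoo} proved that the fractions $\nu/d$ are equidistributed modulo $1$, as $\nu$ runs over the roots modulo $d$ of an irreducible polynomial of degree at least $2$. Kowalski and Soundararajan \cite{KS} showed that this is a property of the Chinese Remainder Theorem: arbitrary sets of residue classes may replace the sets of roots, provided that many primes carry at least two classes. With a single class for each prime their bound is trivial, and the conclusion can fail, since all the classes may come from one rational number. Theorem \ref{thm-structure} deals with this remaining case.

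Let $\CP$ be a set of primes, and let a class $a_p\mod p$ be given for each $p\in\CP$. Let $\CQ(R)$ be the set of square-free $d\le R$ composed of primes from $\CP$. For such $d$, define $a_d\mod d$ by $a_d\equiv a_p\mod p$ for all $p|d$. We measure the distance from these classes to the rational numbers by
\[
\D:=\min_{\rho\ \text{small}}\ \sum_{\substack{p\in\CP,\ \CL^{50}<p\le R\\ a_p\not\equiv\rho\mod p}}\frac1p .
\]

\begin{cor}\label{cor-crt}
For fixed $\epsilon>0$, large $R$, and every arc $I\subset\R/\Z$, we have
\[
\#\Big\{d\in\CQ(R):\frac{a_d}d\in I\Big\}
=|I|\cdot\#\CQ(R)+O_\epsilon\Big(\frac{R}{\CL^{1-\epsilon}}+\frac{R}{\CL}\exp\Big(\sum_{p\in\CP,\ p\le R}\frac1p-\D\Big)\Big).
\]
\end{cor}

When $\CP$ contains all primes, the discrepancy of the points $a_d/d$ is therefore $\ll e^{-\D}+\CL^{-1+\epsilon}$. This has the shape of Hal\'asz's theorem, with the rational numbers in place of the functions $n^{it}$.

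\begin{cor}\label{cor-roots}
Let $G\in\Z[X]$ be irreducible of degree at least $2$, and let $\CP$ be the set of primes modulo which $G$ has a root. For each $p\in\CP$, let $a_p$ be any one such root. Then, for fixed $\epsilon>0$, large $R$, and every arc $I\subset\R/\Z$,
\[
\#\{d\in\CQ(R):a_d/d\in I\}=|I|\cdot\#\CQ(R)+O_{G,\epsilon}\big(R/(\log R)^{1-\epsilon}\big).
\]
In particular, the points $a_d/d$ are equidistributed modulo $1$.
\end{cor}

\subsection{A heuristic argument}

We sketch why Theorem \ref{thm-structure} should hold; the proofs do not rely on this sketch. Think of $d$ as $b\,p\,p_1\cdots p_k$, where $b$ is large, $k$ is a large constant, and $p<p_1<\dots<p_k$ are primes of moderate size. Put $t_b=\lfloor x/b\rfloor$ and $n=p_1\cdots p_k$. Then
\[
e(x/d)\approx e(t_b\overline n/p)\,e(t_b\overline p/n).
\]
If the second factor did not depend on $b$, then the sum over $n$ would be a multilinear Kloosterman sum modulo $p$ with frequency $t_b$. A high moment shows that very few frequencies make such a sum large.

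To control the second factor, we let each $p_i$ run over a random sample of only about $\CL^\delta$ primes. The sample still yields $\CL^{k\delta}$ products, which is enough for the moment estimate. On the other hand, the product $Q$ of all the sampled primes is $R^{o(1)}$, so we can afford to fix $t_b$ modulo $Q$.

Suppose now that there is no cancellation. By the pigeonhole principle, there are nearby integers $b\ne b'$ with $t_b\equiv t_{b'}\mod p$ for many primes $p$. These congruences say that $x$ agrees, modulo all those primes, with one rational number of height at most $R^2$. The size of $x$ has played no part.

Several ingredients are borrowed. High moments of sums of reciprocals are the basis of Karatsuba's method \cite{Kar,BG}. Replacing an average by a short random sample is a device of Croot and Sisask \cite{CS}. Our count of the rational numbers that agree with $x$ is a Johnson-type bound, familiar from Chinese remainder codes \cite{GRS}. The factorizations of $d$ are in the spirit of Montgomery and Vaughan \cite{MV77}, and Section \ref{major} uses Hal\'asz's theorem and a mean square argument from \cite{GHS}.

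\subsection{Outline of the paper}

Section \ref{anatomy} reduces Theorem \ref{thm-structure} to two propositions. The first is proved in Sections \ref{lists} and \ref{collisions}, which contain the main new argument, and the second in Section \ref{height}. In Section \ref{major} we treat the moduli in $\CD$ and prove the upper bound \eqref{upper}. Section \ref{lb} gives the lower bounds and completes the proofs of Theorems \ref{thm-weights} and \ref{thm-mobius}. The two corollaries are deduced in Section \ref{equi}.

\subsection{Notation}

Throughout, $R$ is large and $\CL=\log R$. The letter $p$, with or without subscripts, denotes a prime. We write $P^+(n)$ and $P^-(n)$ for the largest and smallest prime factors of $n$, with $P^+(1)=1$ and $P^-(1)=\infty$. A bar denotes a multiplicative inverse with respect to the relevant modulus.

We use two standard inequalities repeatedly. If $F$ is multiplicative, $0\le F\le1$ and $X\ge2$, then
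\begin{equation}\label{HT}
\sum_{n\le X}F(n)\ll\frac{X}{\log X}\exp\Big(\sum_{p\le X}\frac{F(p)}p\Big);
\end{equation}
see \cite[Theorem III.3.5]{Ten}. The inequalities of Erd\H os--Tur\'an and Koksma \cite[Ch.~2]{KN} show that, for $\Psi$ of period $1$, real numbers $\theta_1,\dots,\theta_n$ and $K\ge1$,
\begin{equation}\label{ETK}
\sum_{j\le n}\Psi(\theta_j)-n\int_0^1\Psi\ll V(\Psi)\Big(\frac nK+\sum_{h\le K}\frac1h\Big|\sum_{j\le n}e(h\theta_j)\Big|\Big).
\end{equation}

\section{The anatomy of a typical modulus}\label{anatomy}

In Sections \ref{anatomy}--\ref{height} we fix $x$, $f$ and $h$ as in Theorem \ref{thm-structure}. We put $\delta=\epsilon/3$ and
\[
w=\CL^{400},\quad Y=\exp(\CL^{1-2\delta}),\quad H=\exp(\CL^{1-\delta/2}),\quad J=\lceil\CL^\delta\rceil,\quad k=\lceil401/\delta\rceil .
\]
In these sections, implied constants may depend on $\delta$ but on nothing else.

\subsection{Rational numbers that agree with $x$}

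Let $\CF$ be the set of reduced fractions $\rho=u/v$ with $1\le v\le H$ and $|u|\le R^2$. It contains every small rational. For $\rho\in\CF$ we write
\[
N(\rho)=vx-u,\qquad\CG(\rho)=\{p:\ p\mid N(\rho)\},
\]
and we note that $(N(\rho),v)=1$. If $\rho'=u'/v'$ is another element of $\CF$, then any prime in $\CG(\rho)\cap\CG(\rho')$ divides $uv'-u'v$, a non-zero integer of size at most $R^3$. Hence
\begin{equation}\label{overlap}
\#\{p>w:\ p\in\CG(\rho)\cap\CG(\rho')\}\le\CL .
\end{equation}

We define $\CR$ to be the set of small rationals $\rho$ such that
\begin{equation}\label{heavy}
\sum_{p\in\CG(\rho),\ w<p\le R}\frac1p\ge\delta\log\CL .
\end{equation}
If $\CR$ had $n=\lfloor2/\delta\rfloor+1$ elements or more, then \eqref{overlap} and inclusion--exclusion would give $\sum_{w<p\le R}1/p\ge2\log\CL-n^2\CL/w$, which is false. So $\#\CR\le2/\delta=6/\epsilon$.

Next, let $P$ be a power of $2$ with $w/2\le P<Y$, and let $\CP(P)$ be the set of primes in $(P,2P]\cap(w,Y]$. We call $\rho\in\CF$ \emph{$P$-popular} if $\CG(\rho)$ contains at least $P^{3/4}$ primes of $\CP(P)$. There are fewer than $2P^{1/4}$ such $\rho$. Indeed, by \eqref{overlap}, any $\lceil2P^{1/4}\rceil$ of them would account for at least $2P-O(P^{1/2}\CL)>P$ primes of $\CP(P)$.

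We call a prime $p\in\CP(P)$ \emph{exceptional} if it lies in $\CG(\rho)$ for two different $P$-popular $\rho$, or for some $\rho\in\CR$ that is not $P$-popular. There are $\ll P^{1/2}\CL+P^{3/4}\ll P^{3/4}$ exceptional primes in $\CP(P)$. So the set $\CE$ of all exceptional primes satisfies
\begin{equation}\label{exc}
\sum_{p\in\CE}\frac1p\ll w^{-1/4}.
\end{equation}

If $p\in\CP(P)\setminus\CE$, then there is at most one $P$-popular $\rho$ with $p\in\CG(\rho)$. When there is one, we call it $\rho(p)$ and put
\[
\CB(p):=\{b\ge1:\ b\mid N(\rho(p))\}.
\]
When there is none, we put $\CB(p)=\emptyset$. By the definition of $\CE$,
\begin{equation}\label{forced}
p\in(w,Y]\setminus\CE,\quad \rho\in\CR,\quad p\in\CG(\rho)\qquad\Longrightarrow\qquad\rho(p)=\rho .
\end{equation}
None of these definitions involves $f$ or $h$.

\subsection{Regular integers}

Write $d=sb$ with $P^+(s)\le H<P^-(b)$. We call $d$, and also $s$, \emph{regular} if:
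\begin{enumerate}
\item[(i)] $s\le R^{1/100}$;
\item[(ii)] $s$ has at least $k+1$ distinct prime factors in $(w,Y]$;
\item[(iii)] $s$ is divisible neither by a prime of $\CE$ nor by the square of a prime $>w$.
\end{enumerate}

\begin{lem}\label{regular}
All but $O(R\CL^{-1+\epsilon})$ of the integers $d\le R$ are regular.
\end{lem}

\begin{proof}
By Rankin's trick, the number of $d\le R$ that fail (i) is at most
\[
R^{1-1/(100\log H)}\prod_{p\le H}\big(1-p^{-1+1/\log H}\big)^{-1}\ll R\CL\exp(-\CL^{\delta/2}/100).
\]
For (ii), let $\omega^*(d)$ count the prime factors of $d$ in $(w,Y]$, and let $z=1/\log\CL$. By \eqref{HT}, the number of failures is at most
\[
z^{-k}\sum_{d\le R}z^{\omega^*(d)}\ll z^{-k}R\,\frac{\log w}{\log Y}\ll R\CL^{-1+2\delta}(\log\CL)^{k+1}.
\]
By \eqref{exc}, condition (iii) fails for $O(Rw^{-1/4})$ integers $d\le R$.
\end{proof}

\subsection{Four classes of moduli}

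Let $d=sb\le R$ be regular, and let $p=p(d)$ be its least prime factor exceeding $w$. Then $p\in(w,Y]\setminus\CE$, and $p$ depends only on $s$.

If $\rho\in\CF$, then $\den(\rho)\le H$. Looking separately at the primes $\le H$ and $>H$, we find that
\begin{equation}\label{split}
d\in\CD(\rho)\quad\Longleftrightarrow\quad b\mid N(\rho)\ \ \text{and}\ \ \den\Big(\frac{x-\rho}{s}\Big)\le\CL^{50}.
\end{equation}
Moreover, $\den(\rho)$ divides $\den((x-\rho)/s)$. Hence $d$ lies in exactly one of the following classes.
\begin{enumerate}
\item[(I)] $b\notin\CB(p)$.
\item[(II)] $b\in\CB(p)$, and either $|\rho(p)|>R\CL^{50}$ or $\den((x-\rho(p))/s)>\CL^{50}$.
\item[(III)] $d\in\CD(\rho(p))$, where $\rho(p)$ is small but not in $\CR$.
\item[(IV)] $d\in\CD(\rho(p))$, where $\rho(p)\in\CR$.
\end{enumerate}

\begin{prop}\label{prop-I}
The sum of $f(d)e(hx/d)$ over class {\rm(I)} is $O(R/\CL)$.
\end{prop}

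\begin{prop}\label{prop-II}
The sum of $f(d)e(hx/d)$ over class {\rm(II)} is $O(R/\CL)$.
\end{prop}

\begin{proof}[Deduction of Theorem \ref{thm-structure}]
Suppose that $d$ is regular and that $d\in\CD(\rho)$ with $\rho\in\CR$. Since $p(d)>\CL^{50}$, we have $p(d)\in\CG(\rho)$, and so $\rho=\rho(p(d))$ by \eqref{forced}. Thus a regular $d$ lies in at most one such set $\CD(\rho)$, and part (b) follows from Lemma \ref{regular}. We also see that class (IV) consists precisely of the regular elements of $\CD$.

For part (a), it remains to count class (III). Fix $p=p(d)$. Every prime factor of $d/p$ is at most $w$ or lies in $\CG(\rho(p))$, and \eqref{heavy} fails for $\rho(p)$. By \eqref{HT}, class (III) has
\[
\ll\sum_{w<p\le Y}\frac{R}{p\CL}\,(\log w)\,\CL^\delta\ll R\CL^{-1+\epsilon}
\]
elements.
\end{proof}

\section{A combinatorial problem modulo a prime}\label{lists}

Let $P,P_1,\dots,P_k$ be powers of $2$ with $w/2\le P\le P_i<Y$ for each $i$. For $i\le k$ and $j\le J$, choose $p_{i,j}$ uniformly from the primes in $(P_i,2P_i]$, all choices being independent. We refer to $(p_{i,j})$ as the \emph{sample}. For $\bj=(j_1,\dots,j_k)\in\{1,\dots,J\}^k$, put
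\[
n_\bj=p_{1,j_1}\cdots p_{k,j_k}.
\]
Given a prime $p\in(P,2P]$, we write $n^*=n^{p-2}$. The map $n\mapsto n^*$ is a multiplicative permutation of $\F_p$, and $n^*\equiv\overline n\mod p$ when $p\nmid n$.

\begin{lem}\label{list}
For each prime $p\in(P,2P]$ there is a positive number $\Lambda_p$, depending only on $p$ and the sample, such that $\E\Lambda_p\ll P^{1/20}$ and the following holds. For any complex numbers $\gamma_\bj$ with $|\gamma_\bj|\le1$, at most $\Lambda_p$ classes $a\mod p$ satisfy
\begin{equation}\label{large}
\Big|\frac1{J^k}\sum_\bj\gamma_\bj\,e(an_\bj^*/p)\Big|\ge\CL^{-4}.
\end{equation}
\end{lem}

\begin{proof}
Let $\nu=\lceil\log(2P)/(400\log\CL)\rceil$, so that $\nu\le\CL<p$. Let $\Gamma_p$ be the proportion of the $J^{2k\nu}$ tuples $(\bj_1,\dots,\bj_{2\nu})$ for which
\begin{equation}\label{cong}
n_{\bj_1}^*+\dots+n_{\bj_\nu}^*\equiv n_{\bj_{\nu+1}}^*+\dots+n_{\bj_{2\nu}}^*\pmod p .
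\end{equation}
By orthogonality, the sum over $a\mod p$ of the $2\nu$-th power of the left side of \eqref{large} is at most $p\Gamma_p$. So we may take $\Lambda_p=p\Gamma_p\CL^{8\nu}$.

It remains to estimate $\E\Gamma_p$. The proportion of tuples for which $(\bj_{\nu+1},\dots,\bj_{2\nu})$ is a permutation of $(\bj_1,\dots,\bj_\nu)$ is at most
\[
\nu!\,J^{-k\nu}\le(\nu/J^k)^\nu\le\CL^{-400\nu}\le1/p,
\]
because $J^k\ge\CL^{401}$.

For any other tuple, \eqref{cong} says that a certain multilinear polynomial of degree $k$ vanishes at the point $(p_{i,j}^*)$. The coefficients of this polynomial are integers in $[-\nu,\nu]$, not all zero, so it is non-zero over $\F_p$. The interval $(P_i,2P_i]$ contains $\gg P_i/\CL$ primes, and at most $P_i/p+1\le3P_i/p$ integers from any class modulo $p$. Hence each of the independent variables $p_{i,j}^*$ takes any given value with probability at most $\alpha$, where $\alpha\ll\CL/p$.

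A non-zero multilinear polynomial of degree at most $k$ in such variables vanishes with probability at most $k\alpha$. This is the Schwartz--Zippel lemma, and it follows by induction on $k$. Indeed, a non-constant polynomial can be written as $XG_1+G_0$, where $G_1\ne0$ has degree at most $k-1$ and neither $G_0$ nor $G_1$ involves the variable $X$. Whenever $G_1$ does not vanish, only one value of $X$ gives zero.

We conclude that $\E(p\Gamma_p)\ll\CL$. Since $\CL^{8\nu}\le(2P)^{1/50}\CL^8$ and $P\ge\CL^{400}/2$, this gives $\E\Lambda_p\ll P^{1/50}\CL^9\ll P^{1/20}$.
\end{proof}

\section{Collisions}\label{collisions}

We keep $P,P_1,\dots,P_k$ as in Section \ref{lists}. Let $g\ge1$ be an integer. Let $\CI$ be a set of positive integers $b\le R/g$ with $P^-(b)>H$, all lying in a half-open interval of length $H$. For $b\in\CI$, write
\[
x=gb\,t_b+r_b\quad\text{with}\quad t_b\in\Z,\quad0\le r_b<gb .
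\]

\subsection{Collisions come from rational numbers}

\begin{lem}\label{collide}
If $b,b'\in\CI$ are distinct, then there are at most $2P^{3/4}$ primes $p\in\CP(P)\setminus\CE$ such that $p\mid t_b-t_{b'}$ and $b\notin\CB(p)$.
\end{lem}

\begin{proof}
Let
\[
\rho=\frac uv=\frac{b'r_b-br_{b'}}{b'-b}
\]
in lowest terms. Then $v\le|b'-b|<H$ and $|u|\le gbb'\le R^2$, so $\rho\in\CF$. From the definition of $t_b$ and $t_{b'}$ we obtain
\begin{equation}\label{key}
(b'-b)N(\rho)=v\,gbb'\,(t_b-t_{b'}).
\end{equation}
Since $P^-(b)>H>|b'-b|$, the integers $b$ and $b'-b$ are coprime. So \eqref{key} shows that $b\mid N(\rho)$.

It also shows that any prime dividing $t_b-t_{b'}$ divides $b'-b$ or lies in $\CG(\rho)$. At most $\CL\le P^{3/4}$ primes divide $b'-b$. If $\rho$ is not $P$-popular, then fewer than $P^{3/4}$ primes of $\CP(P)$ lie in $\CG(\rho)$. If $\rho$ is $P$-popular, then every $p\in\CP(P)\setminus\CE$ that lies in $\CG(\rho)$ has $\rho(p)=\rho$. For such $p$ we have $b\in\CB(p)$, so they are not counted.
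\end{proof}

\subsection{A multilinear estimate}

We write $\E_\bp$ for the average over all tuples $\bp=(p_1,\dots,p_k)$ of primes $p_i\in(P_i,2P_i]$.

\begin{prop}\label{multi}
Let $\beta_p(\bp)$ be complex numbers of modulus at most $1$ that vanish when $p\mid p_1\cdots p_k$. Then
\[
\sum_{p\in\CP(P)\setminus\CE}\ \sum_{b\in\CI\setminus\CB(p)}\Big|\E_\bp\,\beta_p(\bp)\,e\Big(\frac{hx}{gb\,p\,p_1\cdots p_k}\Big)\Big|\ll\frac{PH}{\CL^4}.
\]
\end{prop}

\begin{proof}
All sums over $p$ in this proof run over $\CP(P)\setminus\CE$. We may replace $x/(gb)$ by $t_b$, since this changes each term by $O(h/P)=O(\CL^{-4})$.

Take a sample as in Section \ref{lists}, and put
\[
F_p(t)=\frac1{J^k}\sum_\bj\beta_p(p_{1,j_1},\dots,p_{k,j_k})\,e\Big(\frac{ht}{pn_\bj}\Big).
\]
For each $\bj$, the tuple $(p_{1,j_1},\dots,p_{k,j_k})$ is uniformly distributed. So the average that we have to bound is the expected value of $F_p(t_b)$. As $|F_p|\le1$, it suffices to prove that
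\begin{equation}\label{goal}
\E\,\#\{(p,b):\ b\in\CI\setminus\CB(p),\ |F_p(t_b)|\ge\CL^{-4}\}\ll P^{9/10}H .
\end{equation}

Fix the sample, and let $Q=\prod_{i,j}p_{i,j}$. We have $\log(PQ)\le(kJ+1)\log(2Y)\ll\CL^{1-\delta}$, and hence $PQ\le H$. For each class $c\mod Q$, let $\CI_c=\{b\in\CI:t_b\equiv c\mod Q\}$. Let $m_{p,c}$ be the number of $b\in\CI_c\setminus\CB(p)$ with $|F_p(t_b)|\ge\CL^{-4}$.

If $p\nmid n_\bj$, then
\[
e\Big(\frac{ht}{pn_\bj}\Big)=e\Big(\frac{htn_\bj^*}{p}\Big)\,e\Big(\frac{ht\overline p}{n_\bj}\Big),
\]
and the last factor depends on $t$ only modulo $Q$. Thus, for $t\equiv c\mod Q$, the function $F_p(t)$ is a sum of the kind considered in Lemma \ref{list}, with $a=ht$ and with coefficients independent of $t$. Since $p>h$, the values $t_b$ of the integers counted by $m_{p,c}$ lie in at most $\Lambda_p$ classes modulo $p$. The Cauchy--Schwarz inequality gives
\[
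\frac{m_{p,c}^2}{\Lambda_p}\le\#\{(b,b')\in(\CI_c\setminus\CB(p))^2:\ p\mid t_b-t_{b'}\}.
\]
We sum over $p$, applying Lemma \ref{collide} to the pairs with $b\ne b'$, and find that
\[
\sum_p\frac{m_{p,c}^2}{\Lambda_p}\le P\cdot\#\CI_c+2P^{3/4}(\#\CI_c)^2 .
\]
We now use the Cauchy--Schwarz inequality in $p$ and then sum over $c$. Since $\sum_c\#\CI_c\le2H$, we obtain
\[
\sum_{c}\sum_pm_{p,c}\ll\Big(\sum_p\Lambda_p\Big)^{1/2}\big(\sqrt{PQH}+P^{3/8}H\big)\ll\Big(\sum_p\Lambda_p\Big)^{1/2}P^{3/8}H .
\]
By Lemma \ref{list}, the expected value of $(\sum_p\Lambda_p)^{1/2}$ is $\ll P^{21/40}$. This proves \eqref{goal}.
\end{proof}

\subsection{Proof of Proposition \ref{prop-I}}

A regular $s$ can be written uniquely as $s=g\,p\,p_1\cdots p_k$, where $p<p_1<\dots<p_k$ are its $k+1$ least prime factors exceeding $w$. We place $p$ in $(P,2P]$ and $p_i$ in $(P_i,2P_i]$, where $P$ and the $P_i$ are powers of $2$. We place $b$ in an interval $[jH,(j+1)H)$ with $j\ge0$.

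We replace the condition $sb\le R$ by $sjH\le R$. This only adds terms with $R<d\le R+R^{1/100}H$, so its effect is negligible. All the integers $b$ that now occur satisfy $gb\le R$.

Fix $g,j,P,P_1,\dots,P_k$. We have $f(d)=f(s)f(b)$. The factor $f(s)$ and all the conditions on $s$ can be absorbed into a coefficient $\beta_p(\bp)$ that does not depend on $b$. By Proposition \ref{multi}, these terms contribute
\[
\ll\frac{PH}{\CL^4}\prod_{i=1}^k\frac{P_i}{\log P_i}.
\]
Only parameters with $gPP_1\cdots P_k\le R^{1/100}$ occur, and for these there are $\ll R/(HgPP_1\cdots P_k)$ values of $j$. The total is therefore
\[
\ll\frac{R}{\CL^4}\sum_{g\le R}\frac1g\sum_P\prod_{i=1}^k\sum_{P_i}\frac1{\log P_i}\ll\frac{R(\log\CL)^k}{\CL^2}\ll\frac R\CL .
\]
This proves Proposition \ref{prop-I}. \qed

\section{Rational numbers of large height}\label{height}

In this section we prove Proposition \ref{prop-II}. Fix the prime $p=p(d)$, and write $\rho=\rho(p)=u/v$ and $N=N(\rho)$. Write $s=pm$, so that $w<m\le R^{1/100}$. Since $p\mid N$, the fraction
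\[
\kappa_m:=\frac{x-\rho}{pm}=\frac{N/p}{vm}
\]
has denominator dividing $vm$. In class (II) we have $b\mid N$ and $(b,pvm)=1$, so
\[
\frac{x}{pmb}\equiv\frac{\rho}{pmb}+\kappa_m\overline b\pmod1,
\]
where $\overline b$ is the inverse of $b$ modulo $vm$.

The terms with $b\le2R^{9/10}$ have $d\le2R^{91/100}$ and may be discarded. We split the others into dyadic ranges $m\in(M,2M]$ and $b\in(B,2B]$, where
\[
w/2\le M\le R^{1/100},\qquad B\ge R^{9/10},\qquad pMB\le R .
\]
Each range contributes a sum of the form
\[
\Sigma=\sum_b\sum_{\substack{m\le R/(pb)\\ (b,vm)=1}}\alpha_b\gamma_m\,e\Big(\frac{h\rho}{pmb}+h\kappa_m\overline b\Big),\qquad|\alpha_b|,|\gamma_m|\le1 .
\]
Here either $|\rho|>R\CL^{50}$, or else $\den(\kappa_m)>\CL^{50}$ whenever $\gamma_m\ne0$. We will show that
\begin{equation}\label{bilinear}
\Sigma\ll MB/\CL^4 .
\end{equation}
Summing over $M$, $B$ and $p$ then gives $\ll R\CL^{-3}\log\CL$, which is more than enough.

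By the Cauchy--Schwarz inequality, $|\Sigma|^2\ll B\sum_{m,m'}|\gamma_m\gamma_{m'}S(m,m')|$, where
\[
S(m,m')=\sum_{\substack{b\in I\\ (b,r)=1}}e\Big(\frac\xi b+\kappa\overline b\Big),\qquad
\xi=\frac{h\rho}p\Big(\frac1m-\frac1{m'}\Big),\qquad\kappa=h(\kappa_m-\kappa_{m'}).
\]
Here $r=vmm'\le R^{1/40}$, and $I\subset(B,2B]$ is an interval depending on $m$ and $m'$. Let $q=\den(\kappa)$, which divides $r$.

Suppose first that $|\xi|>B\CL^{16}$. We split $b$ into classes modulo $r$ and apply van der Corput's second derivative test \cite[Corollary 8.13]{IK} in each class. Since $|\xi|\le\CL^2R^2$, this gives
\[
S(m,m')\ll r(|\xi|/B)^{1/2}+B(B/|\xi|)^{1/2}\ll B/\CL^8 .
\]

Suppose next that $|\xi|\le B\CL^{16}$ and $q>\CL^{16}$. The function $b\mapsto\mathbf 1_{(b,r)=1}e(\kappa\overline b)$ has period $r$. Its mean value is $\phi(r)\mu(q)/(r\phi(q))$, by the evaluation of Ramanujan's sum. The function $e(\xi/b)$ has variation $O(\CL^{16})$ on $I$. By partial summation,
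\[
S(m,m')\ll B/\phi(q)+r\CL^{16}\ll B/\CL^8 .
\]

It remains to count, for a given $m$ with $\gamma_m\ne0$, the integers $m'$ for which $|\xi|\le B\CL^{16}$ and $q\le\CL^{16}$. If $|\rho|>R\CL^{50}\ge pMB\CL^{50}$, then the first of these conditions forces $|m-m'|\le4M\CL^{-34}$. Otherwise $\den(\kappa_m)>\CL^{50}$. In this case we note that
\[
hq(m'-m)\kappa_m=m'q\kappa\in\Z .
\]
So, for each $q$, the integer $m'$ lies in a single class to a modulus of size at least $\CL^{50}/(hq)$. In either case the number of $m'$ is
\[
\ll\sum_{q\le\CL^{16}}\Big(\frac{Mhq}{\CL^{50}}+1\Big)\ll\frac M{\CL^{16}} .
\]
Altogether $|\Sigma|^2\ll M^2B^2/\CL^8$, which is \eqref{bilinear}. This completes the proof of Proposition \ref{prop-II}, and hence of Theorem \ref{thm-structure}. \qed

\section{The major moduli}\label{major}

On the sets $\CD(\rho)$ the phase is explicit, but the M\"obius function is restricted to a set of primes about which we know nothing. We therefore need an estimate that is uniform in that set.

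In this section $\Psi$ has period $1$, mean $0$ and $V(\Psi)\le1$, so that $|\Psi|\le1$. We let $q\le\CL^{50}$, and we let $\CG$ be any set of primes not dividing $q$. Put $F(n)=\mu(n)$ if all prime factors of $n$ lie in $\CG$, and $F(n)=0$ otherwise. Implied constants are absolute.

\begin{prop}\label{prop-major}
If $\sqrt R\le X\le R$, $(a,q)=1$ and $|\xi|\le X\CL^{60}$, then
\[
\sum_{X/2<n\le X}F(n)\,\Psi\Big(\frac{a\overline n}q+\frac\xi n\Big)\ll\frac{X}{q^{1/5}\CL^{1/2}}+\frac X{\CL^{3/5}} .
\]
\end{prop}

\subsection{An auxiliary result}

\begin{lem}\label{halasz}
For $1\le M\le4R$, $|t|\le\CL^{200}$ and any character $\chi\mod q$, we have
\[
\frac1M\sum_{m\le M}F(m)\chi(m)m^{it}\ll\frac{(\log\CL)^2}{(\log2M)^{5/8}}+\mathbf 1_{\chi\ \mathrm{real}}\cdot\frac{q^{1/4}\log2q}{(1+|t|)(\log2M)^{1/2}} .
\]
\end{lem}

\begin{proof}
We may assume that $M$ is large. We use Hal\'asz's theorem in the form of \cite[Theorem 1.1]{GHS}. It states that if a multiplicative function has Dirichlet series $G(s)$, and the coefficients of $G'/G$ are bounded in modulus by the von Mangoldt function, then its mean value up to $M$ is
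\[
\ll\frac1{\log M}\int_{1/\log M}^1\max_{|\tau|\le\log M}\frac{|G(1+\sigma+i\tau)|}{1+|\tau|}\frac{\dee\sigma}\sigma+\frac{\log\log M}{\log M}.
\]
In our case $G(s)=\prod_{p\in\CG}(1-\chi(p)p^{it-s})$, and the hypothesis holds.

For every real $\theta$,
\[
\max\{0,-\cos\theta\}\le\tfrac14(1-\cos\theta)^2=\tfrac38-\tfrac12\cos\theta+\tfrac18\cos2\theta .
\]
Put $t'=\tau-t$. Applying this inequality to the argument of $\chi(p)p^{-it'}$ for each $p\nmid q$, we find that
\[
|G(1+\sigma+i\tau)|\ll\sigma^{-3/8}\,|L(1+\sigma+it',\chi)|^{-1/2}\,|L(1+\sigma+2it',\chi^2)|^{1/8},
\]
whatever the set $\CG$ may be.

We now use the classical bounds for $L$-functions to the right of the $1$-line; see Theorems 6.7 and 11.4, Lemma 10.15 and Corollary 11.12 of \cite{MV}. If $\chi$ is not real, or if $|t'|>1$, then both $1/L(1+\sigma+it',\chi)$ and $L(1+\sigma+2it',\chi^2)$ are $\ll(\log\CL)^2$. Hence
\[
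|G(1+\sigma+i\tau)|\ll\sigma^{-3/8}(\log\CL)^2 .
\]
If $\chi$ is real and $|t'|\le1$, then $1/L(1+\sigma+it',\chi)\ll q^{1/2}(\log2q)^2$ and $L(1+\sigma+2it',\chi^2)\ll1/\sigma$. Hence
\[
|G(1+\sigma+i\tau)|\ll\sigma^{-1/2}q^{1/4}\log2q,
\]
and in this case $1+|\tau|\asymp1+|t|$. The lemma follows on integrating over $\sigma$.
\end{proof}

\subsection{Proof of Proposition \ref{prop-major}}

Call the sum $S$. For each reduced class $c\mod q$, let
\[
\Phi_c(y)=\Psi\Big(\frac{a\overline c}q+\frac{\xi e^{-y}}X\Big)\mathbf 1_{(-\log2,0]}(y),
\]
so that $S=\sum_nF(n)\Phi_n(\log(n/X))$. Each $\Phi_c$ has total variation $O(\CL^{60})$.

Put $\eta=\CL^{-62}$, and let $\widetilde\Phi_c$ be the convolution of $\Phi_c$ with $\eta^{-1}\max\{1-|y|/\eta,0\}$. Then $|\Phi_c(y)-\widetilde\Phi_c(y)|$ is at most the variation of $\Phi_c$ on $[y-\eta,y+\eta]$. Summing over $n$ in each class, we see that replacing $\Phi$ by $\widetilde\Phi$ changes $S$ by $O(\CL^{60}(\eta X+q))=O(X/\CL^2)$. The new sum is supported on $n\in[X/3,2X]$.

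Next, we insert the factor $\log n=\log X+O(1)$ and expand it as $\sum_{p|n}\log p$. Writing $n=pm$, we may drop the condition $p\nmid m$ at a cost of $O(X)$. We may also discard the primes $p\le\CL^{1000}$ at a cost of $O(X\log\CL)$. Thus
\begin{equation}\label{blocks}
S\log X=\sum_{M}S_M+O(X\log\CL),
\end{equation}
where $M$ runs over the powers of $2$ in $[1,2X]$, and
\[
S_M=\sum_{M\le m<2M}\ \sum_{\substack{Z/6\le p\le2Z\\ p>\CL^{1000}}}F(m)F(p)(\log p)\,\widetilde\Phi_{pm}\Big(\log\frac{pm}X\Big),\qquad Z:=X/M .
\]

By Fourier inversion, for $(n,q)=1$ we have
\[
\widetilde\Phi_n(y)=\sum_{\chi\mod q}\chi(n)\int_\R c_\chi(t)e^{ity}\dee t,\qquad
c_\chi(t)=\frac1{2\pi\phi(q)}\sum_c\overline\chi(c)\int_\R\widetilde\Phi_c(y)e^{-ity}\dee y .
\]
We claim that
\begin{equation}\label{coeffs}
\sum_\chi\int_\R|c_\chi(t)|^2\dee t\ll1,\qquad c_\chi(t)\ll(\eta t)^{-2},\qquad c_\chi(t)\ll q^{-12/25}.
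\end{equation}
The first bound is Plancherel's identity, and the second comes from the smoothing. For the third, it suffices to show that
\[
\sum_{c\mod q}\chi(c)\Psi(c/q+\theta)\ll q^{1/2+o(1)}
\]
uniformly in $\theta$. If $\chi$ is non-principal, this follows by partial summation from the P\'olya--Vinogradov inequality. If $\chi$ is principal, it follows by M\"obius inversion, because $\sum_{c\mod r}\Psi(c/r+\theta)\ll1$ for every $r\ge1$.

Put $U=\CL^{200}$. By the second bound in \eqref{coeffs}, the range $|t|>U$ contributes $\ll Xq/(\eta^2U)\ll X/\CL^2$ to $S_M$. Hence
\[
S_M\ll\sum_\chi\int_{-U}^U|c_\chi(t)D_1(\chi,t)D_2(\chi,t)|\dee t+\frac X{\CL^2},
\]
where $D_1=\sum_mF(m)\chi(m)m^{it}$ and $D_2=\sum_pF(p)\chi(p)p^{it}\log p$, with the same ranges as in $S_M$.

We may assume that $Z\ge\CL^{1000}/2$, since otherwise $S_M=0$. In particular $Z\ge(qU)^2$. Majorize the indicator function of $[-U,U]$ by a Fej\'er kernel, and use the orthogonality of characters and the Brun--Titchmarsh inequality. This gives
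\[
\sum_\chi\int_{-U}^U|D_2(\chi,t)|^2\dee t\ll\phi(q)U\sum_{\substack{p\equiv p'\mod q\\ |\log(p/p')|\le1/U}}(\log p)(\log p')\ll Z^2 .
\]
There are $q^{o(1)}$ real characters modulo $q$. So Lemma \ref{halasz} and the first and third bounds in \eqref{coeffs} give
\[
\Big(\sum_\chi\int_{-U}^U|c_\chi(t)D_1(\chi,t)|^2\dee t\Big)^{1/2}\ll M\Big(\frac{(\log\CL)^2}{(\log2M)^{5/8}}+\frac{q^{-1/5}}{(\log2M)^{1/2}}\Big).
\]
We apply the Cauchy--Schwarz inequality and sum over $M$ to find that
\[
\sum_M|S_M|\ll X\big(\CL^{3/8}(\log\CL)^2+q^{-1/5}\CL^{1/2}\big).
\]
Together with \eqref{blocks}, this proves the proposition. \qed

\subsection{The upper bound in Theorem \ref{thm-mobius}}

We may assume that $R$ is large and that $V(\Psi)\le1$. Write the given real number as $x+\theta$, with $x\in\Z$ and $0\le\theta<1$. Apply Theorem \ref{thm-structure} to $x$ with $\epsilon=1/10$.

The functions $\mu$ and $\mu^2$ are multiplicative, and $e(h(x+\theta)/d)=e(hx/d)+O(h/d)$. So for each choice of sign and each $h\le\CL^2$,
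\[
\sum_{\substack{d\le R,\ d\notin\CD\\ \mu(d)=\pm1}}e\Big(\frac{h(x+\theta)}d\Big)\ll R\CL^{-9/10}.
\]
By \eqref{ETK} with $K=\CL^2$, the terms $d\notin\CD$ contribute $\ll R\CL^{-9/10}\log\CL$ to the sum in \eqref{upper}. In view of Theorem \ref{thm-structure}(b), it remains to bound the sum over $\CD(\rho)$ for each of the $O(1)$ elements $\rho=u/v$ of $\CR$.

Let $N=vx-u$. Write a square-free $d$ as $gn$, with $n\mid N$ and $(g,N)=1$. Then $(x-\rho)/d=(N/n)/(vg)$ is in lowest terms. Putting $q=vg$, we obtain
\[
\sum_{d\in\CD(\rho)}\mu(d)\Psi\Big(\frac{x+\theta}d\Big)=\sum_{\substack{g\le\CL^{50}/v\\ (g,N)=1}}\mu(g)\sum_{\substack{n\le R/g\\ n|N}}\mu(n)\,\Psi\Big(\frac{N\overline n}{q}+\frac{(\rho+\theta)/g}n\Big).
\]
We bound trivially the terms with $n\ll R/(g\CL)$, and we split the others into ranges $(X/2,X]$ with $R/(g\CL)\le X\le R/g$. Proposition \ref{prop-major} applies to each range, with $\CG$ the set of primes dividing $N$. The total is
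\[
\ll\sum_{g\le\CL^{50}}\frac Rg\Big(\frac1{g^{1/5}\CL^{1/2}}+\frac1{\CL^{3/5}}\Big)\ll\frac R{\sqrt\CL}.
\]
This proves \eqref{upper}. \qed

\section{Lower bounds}\label{lb}

We now make the example of Section \ref{example} precise. Choose $x$ uniformly among the classes modulo $\prod_{p\le R}p$ that satisfy $3x\equiv1\mod p$ for all $p\le R$ with $p\equiv2\mod3$.

Write a square-free $d\le R$ as $gn$, where $n$ is the product of its prime factors that are $\equiv2\mod3$. Then $x$ is fixed modulo $n$ and uniformly distributed modulo $g$. Using the identity $\sum_{j\mod g}\psi(\theta+j/g)=\psi(g\theta)$, we obtain
\[
\E\,e(x/d)=\mathbf 1_{g=1}\cdot e(x/n),\qquad\E\,\psi(x/d)=\psi(x/n)/g .
\]
By \eqref{third},
\[
\operatorname{Im}\big(\mu(n)e(x/n)\big)=-\frac{\sqrt3}2+O\Big(\frac1n\Big),\qquad\mu(n)\psi(x/n)=\frac16+O\Big(\frac1n\Big).
\]

Let $B(T)$ count the square-free $n\le T$ composed of primes $\equiv2\mod3$. By Wirsing's theorem \cite{Wir}, $B(T)\sim cT/\sqrt{\log T}$ for some $c>0$. Hence
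\[
\operatorname{Im}\,\E\sum_{d\le R}\mu(d)e(x/d)\sim-\frac{\sqrt3}2\cdot\frac{cR}{\sqrt{\log R}} .
\]
Similarly, put $E_0(x;T)=\sum_{d\le T}\mu(d)\psi(x/d)$. For $T\le R$ with $T\to\infty$, we have
\begin{equation}\label{mean}
\E\,E_0(x;T)=\frac16\sum_{g\le T}\frac{\mu(g)}gB(T/g)+O((\log T)^2)\sim\frac{c'T}{\sqrt{\log T}},
\end{equation}
where $g$ runs over integers with no prime factor $\equiv2\mod3$, and
\[
c'=\frac c6\prod_{p\not\equiv2\mod3}\Big(1-\frac1{p^2}\Big)>0 .
\]
This completes the proof of Theorem \ref{thm-mobius}.

\begin{proof}[Proof of Theorem \ref{thm-weights}]
Let $E_A(x;R)=\sum_{d\le R}\lambda_d\psi(x/d)$. This is a real periodic function of $x\in\R$ with mean value zero. So \eqref{basic} gives
\[
\sup_x|E_A(x;R)|\le\Delta_A(R)\le2\sup_x|E_A(x;R)| .
\]
The case $A=0$ now follows from Theorem \ref{thm-mobius}. For $A>0$ we have
\[
E_A(x;R)=\frac{A}{(\log R)^A}\int_1^RE_0(x;T)\Big(\log\frac RT\Big)^{A-1}\frac{\dee T}T,
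\]
and
\[
\int_1^R\Big(\log\frac RT\Big)^{A-1}\frac{\dee T}{\sqrt{\log2T}}\sim\frac{\Gamma(A)R}{\sqrt{\log R}}\qquad(R\to\infty).
\]
The upper bound therefore follows from \eqref{upper}. For the lower bound, take $x$ at random as above. Then \eqref{mean} shows that $\E\,E_A(x;R)\sim c'\,\Gamma(A+1)R/(\log R)^{A+1/2}$.
\end{proof}

\section{Equidistribution of the fractions $a_d/d$}\label{equi}

\begin{proof}[Proof of Corollary \ref{cor-crt}]
We may assume that $\epsilon<1/4$. Choose an integer $x$ with $x\equiv a_p\mod p$ for all $p\in\CP$ with $p\le R$. Then $a_d/d\equiv x/d\mod1$ for $d\in\CQ(R)$. Apply Theorem \ref{thm-structure} with $\epsilon/2$ in place of $\epsilon$, taking $f$ to be the indicator function of the square-free integers composed of primes from $\CP$. By \eqref{ETK} with $K=\CL^2$,
\[
\#\{d\in\CQ(R)\setminus\CD:\ a_d/d\in I\}=|I|\cdot\#(\CQ(R)\setminus\CD)+O_\epsilon(R\CL^{-1+\epsilon}).
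\]
If $\rho\in\CR$, then an element of $\CQ(R)\cap\CD(\rho)$ has no prime factor $p>\CL^{50}$ with $a_p\not\equiv\rho\mod p$. So \eqref{HT} gives
\[
\#(\CQ(R)\cap\CD)\ll_\epsilon\frac R\CL\exp\Big(\sum_{p\in\CP,\ p\le R}\frac1p-\D\Big),
\]
and the corollary follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-roots}]
Let $\rho=u/v$ be small. If $a_p\equiv\rho\mod p$, then $p$ divides $v^{\deg G}G(u/v)$. This integer is non-zero, because $G$ has no rational root, and its size is $R^{O_G(1)}$. So there are only $O_G(\CL)$ such primes, and hence
\[
\sum_{p\in\CP,\ p\le R}\frac1p-\D\le\sum_{p\le\CL^{50}}\frac1p+O_G(\CL^{-49})\le\log\log\CL+O_G(1).
\]
The estimate now follows from Corollary \ref{cor-crt}.

Finally, by the Chebotarev density theorem, $\CP$ has a density $\alpha>0$. Wirsing's theorem \cite{Wir} then gives $\#\CQ(R)=R(\log R)^{-1+\alpha+o(1)}$. Taking $\epsilon<\alpha$ proves the equidistribution.
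\end{proof}

\end{document}
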